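# An Algorithmic Meta-Theorem for Graph Minors in Logarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The algorithms of Graph Minors theory, and the meta-theorems for graph modification built on them, remove irrelevant vertices one at a time and must remember which ones are gone. We show that logarithmic memory suffices. Every minor-closed graph class is decidable in deterministic space $c\log n+O(1)$, where $c$ is an absolute constant. For every fixed $k$, the $k$-Disjoint Paths problem is in logarithmic space on all graphs. Hence so is the problem of reaching, by $k$ modifications, a graph that belongs to a given minor-closed class and satisfies a given sentence of first-order logic with disjoint-paths predicates. These results derive from a meta-theorem for properties with representatives of linear size, which also gives Courcelle's theorem in space $c\log n+O(1)$. The proof combines graph reduction, a partition obtained from random walks, and the catalytic evaluation method of Cook and Mertz.

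**Keywords:** Graph Minors, Algorithmic Meta-theorems, Logarithmic Space, Disjoint Paths, Graph Modification Problems.

## 1 Introduction

An algorithmic meta-theorem gives a condition on a problem that guarantees an efficient algorithm. Fomin, Golovach, Stamoulis, and Thilikos [14] proved one for graph modification: in time $f(k,|\varphi|)\cdot n^2$ one can decide whether $k$ modifications turn a graph into a planar model of a first-order sentence $\varphi$. Their proof rests on the *irrelevant vertex technique* of Robertson and Seymour [23], which repeatedly deletes a vertex whose removal does not change the answer. Each deletion depends on the earlier ones, so the technique is sequential and uses polynomial memory. We show that the basic problems it solves require neither.

**Meta-theorems from irrelevant vertices.** Robertson and Seymour used the technique to test for a fixed minor, and to solve $k$-Disjoint Paths for fixed $k$, in cubic time [23]. Both problems now have almost-linear time algorithms [18]. The theorem of [14] has been extended to first-order logic with disjoint-paths predicates (FO+dp) on minor-closed classes [15] and on classes excluding a topological minor [27]. It has also been extended to fragments of counting monadic second-order logic [25, 26]. All these results concern running time.

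**Graph minors in small space.** Let $\mathsf L$ denote deterministic logarithmic space. Undirected connectivity is in $\mathsf L$ [22], and therefore so is planarity [2]. Elberfeld, Jakoby, and Tantau [12] proved Courcelle's theorem [11] in logarithmic space, which covers the minor-closed classes of bounded treewidth. Elberfeld and Kawarabayashi [13] did the same for embeddability in a fixed surface. A general minor-closed class also involves apices, vortices, and clique-sums. To our knowledge, no logarithmic-space algorithm was known for such classes, or for $k$-Disjoint Paths with an arbitrary fixed $k$.

**Our results.** We settle both questions.

**Theorem** (Informal). *Every minor-closed graph class is in $\mathsf L$. So is $k$-Disjoint Paths, for every fixed $k$.*

This is optimal, since recognizing forests is already $\mathsf L$-complete [10]. As $\mathsf L\subseteq\mathsf{NC}^2$, these problems also have parallel algorithms with polylogarithmic running time.

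For minor-closed classes, the factor in front of $\log n$ does not depend on the class. For example, one can decide in space $f(k)+O(\log n)$ whether a graph has treewidth at most $k$, has genus at most $k$, or becomes planar after $k$ vertex deletions. We obtain a bound of the same form for Courcelle's theorem, where the factor in [12] depends on the sentence and the treewidth. For Disjoint Paths on general graphs, and for the modification problems of Corollary 1, our factor does depend on the parameters. We do not improve any running time.

**Techniques.** We shrink the input in $O(\log n/\log\log n)$ rounds. Each round cuts the graph into pieces of size $(\log n)^{\Theta(1)}$ with small total boundary, and replaces every piece by a smallest equivalent one. This is graph reduction in the sense of [4, 7]. It applies beyond bounded treewidth thanks to a theorem of Baste, Sau, and Thilikos [5], by which a smallest equivalent piece has size linear in its boundary.

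The intermediate graphs are never stored. As in Reingold's algorithm [22], a single pointer moves in them through recursive calls. Each round may therefore keep only $O(\log\log n)$ bits on the stack, which creates two difficulties.

First, the vertices of a piece need short addresses. We obtain them by cutting the graph with a fixed short list of walks. Local partitions of minor-free graphs are known from partition oracles [16, 19], but we need one whose queries are non-adaptive. Our construction uses the entropy method for random walks [6, 17], min-wise hashing [8], and a union bound like the one for universal traversal sequences [1].

Second, a piece is too large to be kept on the stack. We compute its replacement with the interpolation method of Cook and Mertz [9], which lets all rounds share one tape.

## 2 Problem definition and preliminaries

Graphs are finite and simple, and logarithms are binary. The notation $O(\cdot)$ hides absolute constants, and a subscript lists any further dependence. A *model* of $H$ in $G$ consists of disjoint connected *branch sets*, one for each vertex of $H$, with an edge between the branch sets of any two adjacent vertices. If a model exists, $H$ is a minor of $G$ and we write $H\preceq G$.

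### 2.1 Pieces and representatives

A *piece* is a graph $P$ with an ordered independent set $\partial P$, its *boundary*. Its other vertices are *inner*.A *context* for $P$ is a graph $F$ with $V(F)\cap V(P)=\partial P$, and we call $P$ a *piece of* $F\cup P$. When we compare two pieces, we identify their boundaries and keep their inner vertices outside the context.

A graph class $\Pi$ has *linear representatives* if it excludes some minor and there is an isomorphism-invariant equivalence $\equiv$, on pieces with equal boundary size, such that:

* **(R1)** if $P\equiv P'$, then $F\cup P\in\Pi\iff F\cup P'\in\Pi$ for every context $F$;
* **(R2)** every piece $P$ of a graph in $\Pi$ is equivalent to a piece with $O_\Pi(|\partial P|+1)$ vertices;
* **(R3)** for pieces with at most $N$ vertices, $\equiv$ is decidable in space $O_\Pi(N^3)$.

**Theorem 1.** *There is an absolute constant $c$ such that every class $\Pi$ with linear representatives is decidable in deterministic space $c\log n+O_\Pi(1)$.*

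**Theorem 2.** *There is an absolute constant $c$ such that each of the following classes $\Pi$ is decidable in deterministic space $c\log n+O_\Pi(1)$:*

1. *any minor-closed class;*
2. *the graphs of treewidth at most $w$ satisfying $\varphi$, for any $w$ and any monadic second-order sentence $\varphi$.*

In $k$-Disjoint Paths we are given a graph with distinct *terminals* $x_1,\dots,x_{2k}$. We ask for vertex-disjoint paths joining $x_{2i-1}$ to $x_{2i}$ for $i=1,\dots,k$.

**Theorem 3.** *For every fixed $k$, $k$-Disjoint Paths is in $\mathsf L$.*

The logic FO+dp extends first-order logic by predicates stating that such paths exist.

**Corollary 1.** *Fix $k$, a minor-closed class $\mathcal H$, and an FO+dp sentence $\varphi$. One can decide in logarithmic space whether at most $k$ vertex deletions, edge deletions, edge contractions, or edge additions turn a given graph into a member of $\mathcal H$ that satisfies $\varphi$.*

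*Proof.* Enumerate the modifications and the values of the variables of $\varphi$ with a fixed number of counters. Test membership in $\mathcal H$ by Theorem 2 and the disjoint-paths predicates by Theorem 3. ∎

### 2.2 Sparsity

A $K_q$-minor-free graph on $n$ vertices has $O_q(n)$ edges [21]. It is therefore $O_q(1)$-degenerate and has $O_q(n)$ cliques. Recursive use of the separator theorem gives the following.

**Proposition 1** ([3, 20]). *For every $s\ge1$, a $K_q$-minor-free graph on $n$ vertices has a set of $O_q(n/\sqrt s)$ vertices whose removal leaves components with at most $s$ vertices.*

We also need a standard consequence of sparsity.

**Observation 1.** *Consider a $K_q$-minor-free bipartite graph with sides $B$ and $Y$.*

1. *The vertices of $Y$ of degree at least $q$ have total degree $O_q(|B|)$.*
2. *Each nonempty set of fewer than $q$ vertices that is the neighborhood of a vertex of $Y$ can be assigned to one of its elements, so that every element receives $O_q(1)$ sets.*

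*Proof.* Match vertices of $Y$ to distinct pairs of their neighbors for as long as possible. The pairs form a $K_q$-minor-free graph on $B$, so $O_q(|B|)$ vertices are matched. The neighborhood of an unmatched vertex is a clique of that graph, and thus has size less than $q$. This gives (1), by sparsity of the subgraph on $B$ and the matched vertices.

It also shows that there are $O_q(|B|)$ distinct nonempty neighborhoods. So some vertex of $B$ lies in $O_q(1)$ neighborhoods of size less than $q$. Assign these to it, delete it together with its neighbors in $Y$, and repeat. ∎

### 2.3 Access to a graph

Until the end of Section 5, we fix $\Pi$ and the input size $n$. Put
$$D=\lfloor(\log n)^{\varepsilon}\rfloor .$$
Here $\varepsilon>0$ is an absolute constant, chosen last, so that the finitely many quantities below of the form $D^{O(1)}$ are at most $\log n$. We assume that $n$, and hence $D$, is large in terms of $\Pi$. Smaller inputs are answered from a table.

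Let $\hat G$ be $G$ together with a new universal vertex, the *apex*. Choose $q$ so that $\hat G$ is $K_q$-minor-free for all $G\in\Pi$. Each edge of $\hat G$ gives two oppositely directed *darts*, and $|G|$ denotes the number of darts.

A *presentation* of $G$ consists of:

* distinct $b$-bit names for the darts, where $b=O(\log n)$ is fixed;
* distinct $b$-bit names for the vertices, with the apex named $0$;
* a cyclic order of the darts leaving each vertex.

The permutation $\rho$ maps a dart to its successor in that order, and $\alpha$ reverses a dart. We use the same letter for a graph and its presentation.

Besides read-only data, our procedures use four kinds of memory:

* one $b$-bit *pointer*;
* a *scratch tape* of $O(\log n)$ bits, which any procedure may overwrite;
* a *catalytic tape* of $O(\log n)$ bits, which every procedure must restore, and whose content must not affect any result;
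* a *stack*.

A presentation has *depth* $s$ if the following operations can be performed with $s$ bits of stack, nested calls included:

1. test whether the pointer holds the name of a dart;
2. apply $\alpha$, $\rho$, or $\rho^{-1}$ to the dart in the pointer;
3. given $j$, return the $j$-th bit of the name of the tail of that dart.

Operations 1 and 3 leave the pointer unchanged. Theorem 1 is a consequence of the following lemma, which describes one round.

**Lemma 1.** *There is a set $\Sigma$ of* seeds, *each of $O(\log\log n)$ bits, and a map from presentations $G$ and seeds $\sigma$ to presentations $G^\sigma$, such that:*

* *(a) $G^\sigma\in\Pi\iff G\in\Pi$, and $|G^\sigma|\le|G|$;*
* *(b) if $G\in\Pi$ and $|G|\ge D$, then $|G^\sigma|\le|G|/D^{1/4}$ for some $\sigma\in\Sigma$;*
* *(c) if $G$ has depth $s$, then $G^\sigma$ has depth $s+O(\log\log n)$. Its operations are fixed procedures that read $\sigma$ and call the operations of $G$.*

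*Proof of Theorem 1.* In the input graph $G_0$, name a dart by its two ends and order the darts at each vertex by name. The operations then need only the scratch tape. Let
$$h=\lceil4\log|G_0|/\log D\rceil=O(\log n/\log\log n).$$
Enumerate all sequences $\sigma_1,\dots,\sigma_h$ of seeds, each sequence taking $O(\log n)$ bits, and put $G_i=G_{i-1}^{\sigma_i}$. By (c), $G_h$ has depth $O(\log n)$.

Count the darts of $G_h$ by running through all names. If there are fewer than $D$, write down the adjacency matrix of $G_h$, indexing the vertices by the ranks of their names. This takes a constant number of $b$-bit counters and $O(D^2)$ further bits.

By (R1) and (R2), $G_h\in\Pi$ exactly when $G_h$, as a piece with empty boundary, is equivalent to one of finitely many fixed members of $\Pi$. Test this by (R3), and accept if some sequence passes. By (a), we accept only members of $\Pi$. By (a) and (b), we accept all of them. ∎

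## 3 The algorithm

### 3.1 Two main lemmata

A vertex of $\hat G$ is *heavy* if it is the apex or has degree more than $D$. Otherwise it is *light*. Define an involution $\beta$ on darts: $\beta(d)=\alpha(d)$ if both ends of $d$ are light, and $\beta(d)=d$ otherwise. Put
$$\mathcal G=\{1,\rho,\rho^{-1},\beta\}.$$
Every word in these letters, or in $\alpha$, acts as a permutation of the darts. Given a labeling $\lambda$ of the darts, a pair $(d,g)$ with $g\in\mathcal G$ is *broken* if $\lambda(d)\ne\lambda(g(d))$.

The first lemma, proved in Section 4, partitions the darts.

**Lemma 2.** *There are a number $M=D^{O(1)}$ and a set $\Sigma$ of $O(\log\log n)$-bit seeds with the following properties. Each seed $\sigma$ determines a prime $p=(\log n)^{O(1)}$ and words $w_1,\dots,w_M$ over $\mathcal G$ of length at most $D^3$, all computable in space $D^{O(1)}$. For every presentation $G$, it also determines a labeling $\lambda$ of the darts such that:*

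* *(i) $\lambda(d)=(w_i(d),j)$ for some $i,j\le M$. Such indices can be computed in space $D^{O(1)}$ from $\sigma$, the relative order of the names of $w_1(d),\dots,w_M(d)$, and the residues of these names modulo $p$;*
* *(ii) if $\hat G$ is $K_q$-minor-free, then some seed gives at most $|G|/D$ broken pairs.*

By (i), if $\lambda(d)=\lambda(d')$, then $d'=w_{i'}^{-1}(w_i(d))$ for some $i,i'$. Also, each label is used by at most $M$ darts.

Now fix a list $u_1,\dots,u_R$ of $D^{O(1)}$ words over $\mathcal G\cup\{\alpha\}$, each of length $D^{O(1)}$, computable from $\sigma$ in space $D^{O(1)}$. The *view* of a dart $d$ is a bit string that records, for all $i$ and $j$:

* how the names of $u_i(d)$ and $u_j(d)$ compare;
* how the names of their tails compare;
* whether the tail of $u_i(d)$ is the apex;
* the residue modulo $p$ of the name of $u_i(d)$.

A view has $D^{O(1)}$ bits, too many to keep on the stack in every round. The second lemma, proved in Section 5, shows that we need not keep it.

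**Lemma 3.** *Let $G$ have depth $s$. With $s+O(\log\log n)$ bits of stack, one can:*

* *(i) apply any $u_i$ or $u_i^{-1}$ to the pointer;*
* *(ii) evaluate, on the view of the dart in the pointer, any function that has $O(\log\log n)$ output bits and is computable in space $D^{O(1)}$. The pointer is left unchanged.*

### 3.2 Proof of Lemma 1

Fix a seed $\sigma$ and its labeling $\lambda$. We construct $G^\sigma$ in four steps.

**Step 1: the separator.** Let $B$ consist of the heavy vertices and the tails of all darts $d$ that occur in a broken pair $(d,g)$. Below, a *component* is a connected component of $\hat G-B$. All darts leaving vertices of one component have the same label, so there are at most $M$ of them.

A *link* of a component $C$ is a dart from $B$ to $C$. Every component has a link, because the apex lies in $B$. A *segment* is a maximal set of darts with the same tail in $B$ and the same label. Two components are *twins* if they have the same neighborhood in $\hat G$.

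**Step 2: the groups.** Among the segments containing one of its links, each component chooses a segment that contains links of as many of its twins as possible, counting itself. Ties are broken by the smallest name of such a link of the component. A *group* is a maximal set of twins that chose the same segment.

A group with common neighborhood $N$ defines a piece $P$ of $G$. Its inner vertices are the vertices of the components in the group, and its boundary is $N$ without the apex. Its edges are the edges of $G$ with an inner end. We order its vertices by name. The *darts of* $P$ are the darts of $\hat G$ with an inner end, including those to and from the apex.

**Step 3: the replacement.** For each such $P$, consider the pieces equivalent to $P$ with at most as many inner vertices. Let $P'$ be the lexicographically first of those with the fewest darts. Replace every $P$ by its $P'$ to obtain $G^\sigma$.

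The pieces have disjoint sets of inner vertices and of edges, so we may think of replacing them one at a time. Hence (R1) gives the equivalence in (a). Since $P$ is itself a candidate, the number of darts does not grow.

**Step 4: the presentation.** Give the darts and inner vertices of $P'$, in a fixed order, the smallest names used by the darts and inner vertices of $P$. All other names stay as they are. At an inner vertex of $P'$, order the darts by name.

At a vertex $v\in B$, replace each dart $d$ in the old cyclic order by a list $L(d)$:

* if $d$ belongs to no piece, then $L(d)=(d)$;
* if $d$ has the smallest name among the darts of a piece $P$ leaving $v$, then $L(d)$ lists the darts of $P'$ leaving $v$, ordered by name;
* otherwise $L(d)$ is empty.

**Proof of (b).** Let $G\in\Pi$ and $m=|G|\ge D$. Take a seed with at most $m/D$ broken pairs. There are at most $m/D+1$ heavy vertices, so $|B|\le3m/D$. At a vertex with more than one segment, every segment contains a dart $d$ for which $(d,\rho)$ is broken. So there are at most $4m/D$ segments.

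Consider a group with neighborhood $N$. By (R2), some candidate in Step 3 has $O_\Pi(|N|)$ vertices: either the representative or $P$ itself. By (R1), this candidate is a piece of a graph in $\Pi$, so it is sparse. Hence $P'$ has $O_\Pi(|N|)$ darts. There are also $O_\Pi(|B|)$ edges inside $B$. It remains to bound the sum of $|N|$ over all groups.

Contract each component to a vertex, delete the edges inside $B$, and apply Observation 1. The groups with $|N|\ge q$ contribute $O_\Pi(|B|)$. We now count the groups with $|N|<q$.

Call a pair $(S,N)$ *popular* if the segment $S$ contains links of at least $\sqrt D$ components with neighborhood $N$. Every link belongs to just one pair, so at most $m/\sqrt D$ pairs are popular. A component with a link in a popular pair chooses a popular pair. These components therefore form at most $m/\sqrt D$ groups.

Every other component has a link at the vertex to which Observation 1(2) assigns its neighborhood. This link lies in an unpopular pair. Each segment occurs in $O_\Pi(1)$ pairs of this kind, and each such pair accounts for fewer than $\sqrt D$ components. So there are $O_\Pi(\sqrt D\cdot m/D)$ of these components.

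Altogether $|G^\sigma|=O_\Pi(m/\sqrt D)$, which is at most $m/D^{1/4}$ for large $D$.

**Proof of (c).** A *hop* is one of the following words: $\alpha$, $\beta$, $\rho^i$ with $|i|\le D$, $w_i$, or $w_i^{-1}$. As the list $u_1,\dots,u_R$ we take all products of $h_0$ hops, for a sufficiently large absolute constant $h_0$. Each of the following items can be read from the view using a bounded number of hops beyond the previous item.

1. The label of a dart and whether its tail is heavy (one hop), and thus whether its tail is in $B$ (three hops).
2. All darts with the same label as a given dart. They lie within two hops.
3. The component containing a given vertex outside $B$, together with its links and its neighborhood. Vertex names tell which neighbors coincide.
4. The segment of a link, and the twins with a link in that segment.
5. The segment chosen by a component.
6. The group of a component.

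So the view of $d$ determines whether $d$ belongs to a piece $P$. If it does, the view determines $P$, the order of its names, and an address $u_i$ for each of its darts. By (R3), exhaustive search finds $P'$ and the data of Step 4 in space $D^{O(1)}$. All darts of $P$ arrive at the same result.

Every name of a dart of $G^\sigma$ is also the name of a dart of $G$. Lemma 3 therefore lets us implement the operations as follows.

* *Testing a name.* Test it in $G$. If it names a dart there, read from the view whether the name is still in use.
* *Applying $\alpha$.* Compute the address of the name of the reversed dart, and move there.
* *Reading a bit of a vertex name.* Compute the address of a dart of $G$ whose tail has that name. Move there, read the bit, and move back.
* *Applying $\rho$.* If the tail is an inner vertex, or the dart is not last in its list, compute the address of its successor and move there. Otherwise, move to the dart $d$ of $G$ whose list $L(d)$ contains it. Apply the permutation $\rho$ of $G$ repeatedly until the pointer reaches a dart with a nonempty list. Then move to the first entry of that list.

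The last loop needs no counter, and it stops at $d$ at the latest. The procedure for $\rho^{-1}$ is symmetric. Beyond the calls to Lemma 3, each procedure stores a constant number of addresses and indices, which take $O(\log\log n)$ bits. ∎

## 4 Proof of Lemma 2

Put $\ell=D^3$, $r=D^{18}$, and $M=r^4\ell^2$.

### 4.1 The labeling

**Fair words.** A *test* consists of:

* a set $X=\{1,\dots,r'\}$ with $r'\le r$;
* a partial map from $X$ to $X$ for each of the four letters of $\mathcal G$;
* elements $x,y\in X$ and a number $t\le\ell$.

A word of length $\ell$ *passes* the test if its first $t$ letters, applied in turn to $x$, are all defined and lead to $y$. A list of $M$ such words is *fair* if, for every test, the fraction of its words that pass is within $1/(r\ell)$ of the probability that a uniformly random word passes.

There are $2^{O(r\log r)}$ tests. By Hoeffding's inequality, a random list fails on a given test with probability at most $2e^{-2r^2}$. So a fair list exists. Exhaustive search finds the first one in space $D^{O(1)}$.

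**Seeds and labels.** Let $\mathcal P$ be the set of the first $2M^2b\ell$ primes, and let $Q$ be the least prime above $M\cdot\max\mathcal P$. Then $Q=(\log n)^{O(1)}$. A seed consists of a number $t$ with $0\le t<\ell$, a prime $p\in\mathcal P$, and a polynomial $\pi$ of degree at most two over $\mathbb F_Q$.

Let $w_i$ consist of the first $t$ letters of the $i$-th fair word. Let $\nu_d(u)$ be the fraction of indices $i$ with $w_i(d)=u$, and put
$$A_d=\{(u,j):1\le j\le M\nu_d(u)\}.$$
Then
$$|A_d|=M,\qquad |A_d\triangle A_{d'}|=M\|\nu_d-\nu_{d'}\|_1 .\tag{1}$$

Identifying darts with their names, give the pair $(u,j)$ the *key* $(u\bmod p)M+j-1$ and the *value* $\pi(\text{key})\in\{0,\dots,Q-1\}$. Order all pairs by value, breaking ties by $u$ and then by $j$. Define $\lambda(d)$ as the first pair in $A_d$. This gives (i).

### 4.2 Few pairs are broken

Assume that $\hat G$ is $K_q$-minor-free, and let $m=|G|$. Expectations over $d$ refer to a uniformly random dart.

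**Claim 1.** *The darts can be partitioned into blocks of size at most $r$ so that at most $m/\ell^2$ pairs $(d,g)$, with $g\in\mathcal G$, have $d$ and $g(d)$ in different blocks.*

*Proof.* Apply Proposition 1 with $s=D^{17}$ to the subgraph induced by the light vertices. Form one block from the darts leaving each remaining component, and one from the darts leaving each removed vertex. Only $\beta$ leaves these blocks, and it does so for $O_q(D\cdot m/D^{17/2})$ darts.

At a heavy vertex with at most $r$ darts, all its darts form one block. At any other heavy vertex, cut the cyclic order into arcs of length between $D^{17}$ and $r$. This adds at most $2m/D^{17}$ pairs. For large $D$, the total is at most $m/D^6$. ◇

The blocks are used only in the analysis. Let $\mu_d^t$ be the distribution of the image of $d$ under $t$ independent uniform letters. Let $e(d)$ be the probability that this walk leaves the block of $d$ within $\ell$ steps. Letters are permutations, so a walk from a uniform dart is uniform at every step. Claim 1 thus gives
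$$\mathbb E_d\,e(d)\le1/\ell .\tag{2}$$

**Claim 2.** *There is a $t<\ell$ such that, for every $g\in\mathcal G$,*
$$\mathbb E_d\|\nu_d-\nu_{g(d)}\|_1=O\big(\sqrt{\log D/\ell}\big).$$

*Proof.* Let $E_t$ be the average over $d$ of the entropy of $\mu^t_d$, so that $E_0=0$. A walk of length $\ell$ that stays in its block has at most $r$ possible endpoints, and any walk has at most $4^\ell$. Conditioning on whether it stays, and using (2), we get
$$E_\ell\le1+\log r+\tfrac1\ell\cdot2\ell .$$
So $E_{t+1}-E_t\le\delta:=(\log r+3)/\ell$ for some $t<\ell$.

The distribution $\mu_d^{t+1}$ is the average of $\mu^t_{g(d)}$ over $g\in\mathcal G$, and $g(d)$ is uniform when $d$ is. Therefore
$$E_{t+1}-E_t=\mathbb E_{d,g}\,\mathrm{KL}\big(\mu^t_{g(d)}\,\big\|\,\mu_d^{t+1}\big).$$
By the inequalities of Pinsker and Jensen,
$$\mathbb E_{d,g}\|\mu^t_{g(d)}-\mu^{t+1}_d\|_1\le\sqrt{2\delta}.$$
One of the four letters is the identity. So the triangle inequality gives, for each $g$,
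$$\mathbb E_d\|\mu^t_{g(d)}-\mu^t_d\|_1\le4\sqrt{2\delta}.$$

It remains to compare $\mu_d^t$ with $\nu_d$. Apply fairness to the block of $d$, with the letters undefined wherever they leave it. The contributions to $\mu_d^t$ and to $\nu_d$ of the walks that stay in the block differ by at most $1/\ell$ in $\ell_1$-norm. The remaining masses are at most $e(d)$ and $e(d)+1/\ell$, respectively. By (2),
$$\mathbb E_d\|\mu_d^t-\nu_d\|_1\le4/\ell .$$
The claim follows. ◇

Fix this $t$, and choose $p$ and $\pi$ uniformly at random. Consider a pair $(d,g)$ and put $U=A_d\cup A_{g(d)}$. The pair is broken only if the first element of $U$ lies in $A_d\triangle A_{g(d)}$.

At most $2M$ darts occur in $U$. Two distinct names are congruent modulo at most $b$ primes. So, except with probability $1/\ell$, the elements of $U$ have distinct keys. Fix such a $p$. The values of the elements of $U$ are then uniform and 3-wise independent.

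Let $x\in U$, and condition on $x$ having value $z\ge1$. The number of elements with a smaller value is a sum of pairwise independent indicators, with mean at least $(M-1)z/Q$. By Chebyshev's inequality, this number is zero with probability at most $Q/((M-1)z)$. Hence $x$ is first with probability at most
$$\frac1Q+\sum_{z=1}^{Q-1}\frac1{(M-1)z}=O\Big(\frac{\log D}{M}\Big).$$
Here we used $\log Q=O(\log\log n)=O(\log D)$. By (1), the pair $(d,g)$ is broken with probability at most
$$1/\ell+O(\log D)\cdot\|\nu_d-\nu_{g(d)}\|_1 .$$
By Claim 2, the expected number of broken pairs is $O\big(m(\log D)^{3/2}/D^{3/2}\big)$. For large $D$ this is at most $m/D$, which proves (ii). ∎

## 5 Proof of Lemma 3

**Moving and comparing.** To apply a word over $\alpha$ and $\rho^{\pm1}$, we keep its index and a position in it on the stack, and recompute each letter on the scratch tape. The inverse word is applied in the same way.

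To compare the names at two addresses, run through the positions $j=1,\dots,b$. For each $j$, go to the first address, read the $j$-th bit, and return. Then do the same for the second address. Names of tails are compared likewise. The counter $j$ takes $O(\log\log n)$ bits.

We can now test whether the tail of $d$ is heavy, by reading its name and comparing $d$ with $\rho^i(d)$ for $1\le i\le D$. This implements $\beta$, and with it all the words $u_i$, which proves (i).

A bit of a residue is obtained by going to its address, computing the residue from the pointer on the scratch tape, and returning. So each single bit of the view can be computed with $s+O(\log\log n)$ bits of stack, with the pointer and the catalytic tape left unchanged.

**Evaluating a function of the view.** This is the procedure of Cook and Mertz [9]. We compute the output one bit at a time, so consider a function $f:\{0,1\}^N\to\{0,1\}$, where $N=D^{O(1)}$ is the length of a view. On strings that are not views, $f$ may take any value computable in the same space.

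Fix a prime field $\mathbb F$ with $N+2\le|\mathbb F|\le2N+4$. The catalytic tape holds a vector $\tau\in\mathbb F^N$. The multilinear extension of $f$ is
$$\tilde f(y)=\sum_{a\in\{0,1\}^N}f(a)\prod_{j=1}^N\big(a_jy_j+(1-a_j)(1-y_j)\big).$$
It can be evaluated at the content of the catalytic tape using only the scratch tape.

Let $x$ be the view. The polynomial $\xi\mapsto\tilde f(\xi\tau+x)$ has constant term $f(x)$ and degree at most $N\le|\mathbb F|-2$. Since $\sum_{\xi\ne0}\xi^i=0$ for $1\le i\le|\mathbb F|-2$, we have
$$f(x)=-\sum_{\xi\in\mathbb F\setminus\{0\}}\tilde f(\xi\tau+x),$$
whatever $\tau$ is. For each $\xi\ne0$, we do the following.

1. Multiply the catalytic tape by $\xi$.
2. For $j=1,\dots,N$, compute the bit $x_j$ and add it to the $j$-th entry.
3. Evaluate $\tilde f$ on the tape and add the result to an accumulator.
4. Compute each $x_j$ again and subtract it. Then divide the tape by $\xi$.

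The calls that compute $x_j$ may use the same catalytic tape, since they restore it and their results do not depend on it. During these calls we keep on the stack only $\xi$, $j$, the accumulator, and the output bits found so far. These take $O(\log\log n)$ bits. At the end the tape again holds $\tau$. This proves (ii). ∎

## 6 Proof of Theorem 2

**Minor-closed classes.** We use the linear bound on representatives due to Baste, Sau, and Thilikos.

**Proposition 2** ([5]). *For all $q$ and $h$ there is a constant $\gamma$ with the following property. Let $P$ be a $K_q$-minor-free piece with $|\partial P|\ge1$. There is a piece $P'$ with the same boundary and at most $\gamma|\partial P|$ vertices such that*
$$H\preceq F\cup P\iff H\preceq F\cup P'$$
*for every graph $H$ with at most $h$ vertices and at most $h$ edges, and every context $F$ in which $\partial P$ is independent.*

A minor-closed class is defined by finitely many excluded minors [24]. It therefore suffices to treat the class $\Pi$ of $H$-minor-free graphs. Adding a universal vertex to both $H$ and $G$ does not change whether $H\preceq G$. After doing so three times, we may assume that $H$ is connected and has minimum degree at least three.

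Put $P\equiv P'$ if $H\preceq F\cup P\iff H\preceq F\cup P'$ for all contexts $F$. Then (R1) holds by definition.

Subdividing an edge does not affect the presence of a minor of minimum degree at least three. So we may subdivide the edges of $F$ inside the boundary, and Proposition 2 gives (R2) for nonempty boundaries. An $H$-minor-free piece with empty boundary is equivalent to the empty graph, because $H$ is connected.

For (R3), suppose that $H\preceq F\cup P$ and $H\not\preceq F\cup P'$. Fix a model of $H$ in $F\cup P$. Delete the non-boundary vertices of $F$ that it does not use. Then repeatedly contract edges of $F$ that lie inside a branch set and have a non-boundary end.

The resulting context still distinguishes $P$ from $P'$. Each of its non-boundary vertices is a whole branch set, so it has at most $|\partial P|+|V(H)|$ vertices. All contexts of this size, and all models, can be enumerated in space $O_H(N^2)$. Theorem 1 now applies.

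**Bounded treewidth.** Having treewidth at most $w$ is a minor-closed property, so it is expressible in monadic second-order logic. Thus $\Pi$ is defined by a sentence of some quantifier rank $z$, and it excludes $K_{w+2}$.

Put $P\equiv P'$ if the two pieces satisfy the same sentences of rank $z$, with the boundary vertices as constants. The composition lemma for monadic second-order logic (see [11]) says that $\equiv$ is preserved by gluing, which gives (R1). The Ehrenfeucht–Fraïssé game can be solved in space $O_z(N^2)$, which gives (R3).

For (R2), take a binary tree decomposition of $P$ of width at most $w$. Mark the root and one bag containing each boundary vertex, and close the marked set under lowest common ancestors. There are $O(|\partial P|+1)$ marked bags and $O(|\partial P|+1)$ unmarked subtrees.

Each unmarked subtree defines a piece whose boundary lies in at most two marked bags. On pieces with at most $2w+2$ boundary vertices, $\equiv$ has finitely many classes. Replacing each of these pieces by a smallest equivalent one proves (R2). ∎

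## 7 Proof of Theorem 3

We first solve the problem on graphs without a large clique minor. We then remove all large clique minors in $2k+1$ passes.

### 7.1 Graphs without a large clique minor

**Lemma 4.** *For fixed $k$ and $s$, $k$-Disjoint Paths on $K_s$-minor-free graphs is in $\mathsf L$.*

*Proof.* Assume $s\ge2k+1$. Obtain $G^+$ by attaching to each terminal $x_j$ a clique $Q_j$ on $s+j$ vertices that meets $G$ only in $x_j$. Let $H$ have $k$ components, the $i$-th consisting of $K_{s+2i-1}$ and $K_{s+2i}$ joined by an edge. If the paths exist, then $H\preceq G^+$.

Conversely, take a model of $H$ in $G^+$. For each of the $2k$ cliques of $H$, its branch sets restrict to a model of that clique in a single block of $G^+$. This block cannot lie in $G$, and no $Q_j$ is large enough to serve two cliques. Comparing sizes, the model of $K_{s+j}$ contains all of $Q_j$, and in particular $x_j$.

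So the components of $H$ give disjoint connected sets, each containing its pair of terminals. These sets contain the required paths. Theorem 2 completes the proof. ∎

### 7.2 Removing large clique minors

We use the following form of the theorem of Robertson and Seymour on generic folios.

**Proposition 3** ([23, Section 5]). *For every $z$ there is an $s_0(z)$ with the following property. Let $G$ have a model of $K_s$ with $s\ge s_0(z)$, and let $Z\subseteq V(G)$ with $|Z|\le z$. Suppose that no set $C\subseteq V(G)\setminus Z$ with $|N(C)|<|Z|$ contains a branch set. Then $G$ has a model of $K_{|Z|}$ with one vertex of $Z$ in each branch set.*

A *pocket* is a set $A$ of non-terminal vertices, and its *order* is $|N(A)|$. Its *torso* is $G[N[A]]$ with $N(A)$ made into a clique. We use the standard inequalities
$$|N(A\cap A')|+|N(A\cup A')|\le|N(A)|+|N(A')|,\tag{3}$$
$$|N(A\setminus N[A'])|+|N(A'\setminus N[A])|\le|N(A)|+|N(A')|.\tag{4}$$
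An instance is *$(j,s)$-tame* if no pocket of order less than $j$ induces a graph with a $K_s$ minor.

**Lemma 5.** *Fix $j\le2k$ and $s\ge\max\{s_0(2k),1\}$, and put $t=s+2j$. A $(j,s)$-tame instance can be transformed in logarithmic space into an equivalent $(j+1,t)$-tame instance.*

*Proof.* A *core* of a pocket $A$ is a model of $K_t$ in its torso. A subset $X\subseteq A$ *holds* the core if it contains one of its branch sets. In that case $X$ contains every branch set that avoids $N(X)$. Tameness therefore gives:

> (∗) If $X$ holds a core and has order at most $2j$, then $G[X]$ has a $K_s$ minor, and every pocket containing $X$ has order at least $j$.

Call a pocket *rich* if it is connected, has order $j$, and has a core. A rich pocket holds each of its own cores.

Suppose that $A$ is rich and that $A^*\supseteq A$ is a connected pocket of order at most $j$. Then $A^*$ is rich too. Indeed, by (∗) it has order $j$. By (∗) and Menger's theorem, there are $j$ disjoint paths from $N(A^*)$ to $N(A)$ in $G[N[A^*]\setminus A]$. Contracting them shows that the torso of $A$ is a minor of the torso of $A^*$.

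**Making the pockets disjoint.** Let $A_1,\dots,A_r$ be the inclusion-maximal rich pockets. Fix $i\ne l$ and a core of $A_i$. Some branch set avoids $N(A_i)\cup N(A_l)$. So either $A_i\cap A_l$ or $A_i\setminus N[A_l]$ holds the core, and both sets have order at most $2j$.

In the first case, (∗) and (3) show that $A_i\cup A_l$ has order at most $j$. It is then rich, contrary to maximality. So $A_i\setminus N[A_l]$ holds the core. The same is true with $i$ and $l$ exchanged. By (∗) and (4), the set $A_i\setminus N[A_l]$ has order exactly $j$.

If two subsets of $A_i$ of order $j$ hold a core, then so do their intersection and their union. By (∗) and (3), both have order $j$. By induction,
$$A_i'=A_i\setminus\bigcup_{l\ne i}N[A_l]$$
has order $j$ and holds every core of $A_i$. The sets $A_i'$ are pairwise disjoint and pairwise non-adjacent.

**The new instance.** Obtain $G'$ by deleting each $A_i'$ and making $N(A_i')$ a clique. A solution in $G$ gives one in $G'$, by shortcutting its subpaths through the sets $A_i'$.

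For the converse, fix a core of $A_i$. At least $s$ of its branch sets lie in $A_i'$. By (∗), no subset of $A_i'$ of order less than $j$ contains one of them. Apply Proposition 3 to $G[N[A_i']]$ with $Z=N(A_i')$. It shows that the new clique arises by contracting parts of $A_i'$ onto the vertices of $N(A_i')$ and deleting the rest. Thus $G'$ is a minor of $G$ in which no two terminals are merged, and solutions lift from $G'$ to $G$.

**Tameness.** Suppose that a pocket $C$ of $G'$ of order at most $j$ contains a model of $K_t$. Add to $C$ every $A_i'$ that has a neighbor in $C$. Each $N(A_i')$ is a clique in $G'$, so the result is a pocket of $G$ of order at most $j$. The model lifts to this pocket, and each lifted branch set contains a vertex of $G'$.

The component containing the lifted model has order $j$, by the tameness of $G$. It is therefore rich, and lies in some $A_i$. The lifted model is then a core of $A_i$. So one of its branch sets lies entirely in $A_i'$, which contains no vertex of $G'$. This is a contradiction.

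**Space.** A connected pocket of order $j$ is specified by its neighborhood and one of its vertices. Membership in it is testable in logarithmic space [22], and so is richness, by Theorem 2. Maximality, membership in $A_i'$, and adjacency in $G'$ are then tested by enumerating a bounded number of such specifications. ∎

*Proof of Theorem 3.* Every instance is $(0,s)$-tame for every $s$. Apply Lemma 5 for $j=0,\dots,2k$. This is a composition of a fixed number of logarithmic-space transformations. It produces an equivalent $(2k+1,s')$-tame instance, where $s'$ depends only on $k$.

The set of all non-terminals is a pocket of order at most $2k$, so it induces no $K_{s'}$ minor. The graph therefore has no $K_{s'+2k}$ minor, and Lemma 4 decides the instance. ∎
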